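\documentclass[11pt]{amsart}

\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[square]{natbib}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\load}{\operatorname{load}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\defn}[1]{\textbf{#1}}

\title[Weak ORRW has linear range for $d\geq4$]{Weakly once-reinforced random walk on $\Z^d$\\ has linear range for $d\geq4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

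\begin{abstract}
Once-reinforced random walk gives weight $\beta\geq1$ to the edges it has crossed and weight one to all others. \citet{BouRabeePeres2026} proved that its expected range after $n$ steps on $\Z^d$ is at least of order $(n/\beta)^{d/(d+1)}$. We raise the exponent to one when $d\geq4$ and $\beta$ is close to one: the size of the range divided by $n$ converges almost surely to a positive constant. In the same regime the walk is transient and scales to Brownian motion, which \citet{ElboimKozma2026} proved for $d\geq6$. Dimension three remains open.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

\defn{Once-reinforced random walk}, introduced by \citet{Davis1990}, remembers only which edges it has crossed. These edges have weight $\beta\geq1$ and all others have weight one. Each step is drawn from the edges at the current site in proportion to their weights.

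Beffara and Sidoravicius conjectured that the walk on $\Z^d$ has two regimes when $d\geq3$; see \citet{Beffara2011} and \citet[Section~1.1]{ElboimKozma2026}. For large $\beta$ it should be recurrent and visit about $n^{d/(d+1)}$ sites in $n$ steps. For $\beta$ near one it should be transient and resemble simple random walk.

\citet[Theorem~1.1]{BouRabeePeres2026} proved that, for all $d\geq2$ and $\beta\geq1$, the expected number of visited sites is at least $c(n/\beta)^{d/(d+1)}$. If the conjecture is correct, this exponent is sharp for large $\beta$ and can be improved for weak reinforcement. The weakly reinforced walk was understood only for $d\geq6$ \citep[Theorem~1]{ElboimKozma2026}. In dimensions four and five, neither transience nor a larger exponent was known for any $\beta>1$. We prove both, with the optimal exponent.

\subsection{Main results}\label{ssec:main-results}

Let $(X_n)_{n\geq0}$ be the walk started at the origin of $\Z^d$, with law $\P_\beta$ and expectation $\E_\beta$. Write $E_n$ for the set of edges crossed in the first $n$ steps, and $R_n\coloneqq\{X_0,\ldots,X_n\}$ for the \defn{range}. The \defn{local time} of a set $A$ is $L_n(A)\coloneqq\#\{0\leq j\leq n:X_j\in A\}$, and $L_n(z)\coloneqq L_n(\{z\})$.

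\begin{theorem}[Linear range]\label{thm:main}
Let $d\geq4$. There are constants $\beta_0>1$ and $c>0$, depending only on $d$, such that for every $\beta\in[1,\beta_0]$,
\[
\E_\beta|R_n|\geq cn\qquad\text{for every }n\geq0\,.
\]
Moreover, $|R_n|/n$ converges almost surely to a constant $\varrho(\beta,d)\geq c$.
\end{theorem}

Since $|R_n|\leq n+1$, the order of growth is optimal. For $\beta=1$ the convergence is the law of large numbers of \citet{DvoretzkyErdos1951}. The next two theorems strengthen Theorems~1.2 and~1.3 of \citet{BouRabeePeres2026} in the same regime. Their constants depend only on $d$.

\begin{theorem}[Lower tail]\label{thm:tail}
Let $d\geq4$ and $\beta\in[1,\beta_0]$. Then, for every $n\geq1$,
\[
\P_\beta\{|R_n|<cn\}\leq\exp(-n^c)\,.
\]
\end{theorem}

\begin{theorem}[Transience]\label{thm:transience}
Let $d\geq4$ and $\beta\in[1,\beta_0]$. Then, for every $z\in\Z^d$ and $k\geq1$,
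\[
\P_\beta\{L_\infty(z)>k\}\leq C\exp(-k^c)\,.
\]
In particular, the walk is transient and $\sup_z\E_\beta L_\infty(z)\leq C$.
\end{theorem}

\begin{theorem}[Invariance principle]\label{thm:clt}
Let $d\geq4$ and $\beta\in[1,\beta_0]$. There is $D\in[1/(2d),2/d]$ such that $(n^{-1/2}X_{\lfloor nt\rfloor})_{t\geq0}$ converges in law, uniformly on compact time intervals, to Brownian motion with covariance matrix $DI$.
\end{theorem}

For $d\geq6$, transience and Theorem~\ref{thm:clt} are due to \citet{ElboimKozma2026}. Our proof is the same for all $d\geq4$ and does not rely on their results. It does not reach $d=3$, and it says nothing about large $\beta$; see Section~\ref{sec:questions}.

\subsection{Proof overview}\label{ssec:proof-overview}

We argue by induction on a spatial scale $r$. The state of the walk is \emph{regular} if its next displacement, of size a little less than $r$, has nearly zero mean and nearly isotropic covariance. A crowded trace may destroy regularity, so we attach to each cube a \emph{load}, a truncated form of its local time. The induction hypothesis says that the walk is very likely to be regular near a cube for as long as the load of that cube is at most $r^{2+\eta}$, where $\eta$ is small. This must hold even if an adversary controls the walk far from the cube.

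\medskip
\noindent\textbf{Step 1. Pass load bounds to smaller cubes.}
Where the walk is regular, its smoothed local time is nearly harmonic. The minimum of this function and a suitable constant is nearly superharmonic everywhere, including where we know nothing about the walk. The weak Harnack inequality then shows that few small cubes are overloaded. A test function that is constant on those cubes shows that no cube of intermediate size is overloaded (Proposition~\ref{prop:A}). Because of the truncation, the argument tolerates many failures at the smaller scale.

\medskip
\noindent\textbf{Step 2. Trade accuracy for probability.}
Adding up displacements of size about $r^{4/5}$ gives regularity at scale $r$ with a worse error term. Again many failures can be tolerated, so this weak form of regularity fails only with stretched-exponentially small probability (Proposition~\ref{prop:W}).

\medskip
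\noindent\textbf{Step 3. Recover the accuracy by a coupling.}
We couple the walk with a walk that has no past. Both copy the increments of a third, independent walk, and we restart when this fails. Each contact with an earlier piece of trace causes a failure with probability at most $2(\beta-1)$. For $d\geq4$, Step~2 bounds the expected number of contacts by $C\log r$ (Section~\ref{sec:hitting}). By Jensen's inequality, an attempt survives with probability at least $r^{-C(\beta-1)}$. Failed attempts are shared by the two walks and cost nothing, so the walks end within a small power of $r$ of each other (Proposition~\ref{prop:S}). This closes the induction.

\subsection{Related work}\label{ssec:related-work}

\subsubsection{Weak reinforcement}
The closest work is \citet{ElboimKozma2026}. We take from it the adversary, which they call the demon, and the supermartingale that makes distant cubes effectively independent (Lemma~\ref{lem:product}). Restarting a coupling at times when the nearby past is sparse goes back to \citet{ElboimSly2022}. It is also used by \citet{ElboimKozma2026} and \citet{ElboimGloriaHernandez2025}.

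Elboim and Kozma bound the capacity of the trace and convert this into a bound on its volume. They explain that the conversion loses too much in dimension five. Step~1 replaces that argument. Dimension four has a further difficulty: two independent random walk paths intersect almost surely \citep{Lawler1991}, so the chance of avoiding the past tends to zero with the scale. Step~3 needs only that it decays like a small power. Multiscale inductions that tolerate a few bad boxes are familiar from random walk in random environment \citep{BricmontKupiainen1991,SznitmanZeitouni2006}.

\subsubsection{Arbitrary reinforcement}
\citet{CollevecchioTarres2025} proved a range lower bound with exponent $d/(d+2)$ for every $\beta$, and \citet{BouRabeePeres2026} improved it to $d/(d+1)$. We use a martingale identity from the latter paper in Lemma~\ref{lem:crude}. The matching upper bound for large $\beta$ is open. Limit shapes are known for the related centrally excited walks \citep{BouRabeeNguyenPeresSingh2026}.

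\subsection{Notation and conventions}

\begin{itemize}
\item We fix $d\geq4$. Constants $C,c>0$ depend only on $d$, and in particular not on $\beta$. They may change between occurrences. ``Large'' means larger than such a constant.
\item $|x|$ is the Euclidean norm and $B(x,s)$ the closed Euclidean ball. $\Delta$ is the Laplacian on $\R^d$. On $\Z^d$ we write $\Delta_1f(x)\coloneqq\sum_{y\sim x}(f(y)-f(x))$.
\item A \defn{scale} is a power of two. A \defn{cube} of side $r$, where $r$ is a scale, is a set $rz+\{0,\ldots,r-1\}^d$ with $z\in\Z^d$. The one containing $y$ is $Q_r(y)$.
\item If $Q$ has side $r$, then $Q^{(k)}$ is the set of sites within sup-norm distance $2kdr$ of $Q$, and $Q^*\coloneqq Q^{(6)}$. These sets are unions of cubes of side $r$.
\item We use the exponents
\[
\gamma\coloneqq\frac1{100},\qquad \eta\coloneqq\frac\gamma d,\qquad b\coloneqq\frac\eta{20d},\qquad a\coloneqq\frac b{2d},\qquad C_0\coloneqq3d\,.
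\]
\end{itemize}

We also use standard facts about simple random walk \citep[Chapters~4 and~6]{LawlerLimic2010}. Let $U$ be a box of side between $r$ and $Cr$, and let $G$ be the Green function of the walk killed on leaving $U$. Then $G(x,y)\leq C(1+|x-y|)^{2-d}$. For $x,y$ at distance at least $r$ from $U^c$, we have $G(x,y)\geq cr^{2-d}$, and $h(x)\leq Ch(y)$ for every nonnegative $h$ harmonic in $U$. Finally, the probability of ever hitting a cube of side $\ell$ from distance $u$ is at most $C(\ell/(\ell+u))^{d-2}$.

\section{Regular states, loads and explorations}\label{sec:setup}

\subsection{Regular states}

A \defn{state} is a pair $(E,x)$ consisting of a set of edges and a site. The walk from $(E,x)$ starts at $x$ and treats the edges of $E$ as already crossed. It is \defn{fresh} if $E=\varnothing$. For a scale $r$, let
\[
t_r\coloneqq\lfloor r^{2-4\gamma}\rfloor,\qquad s_r\coloneqq r^{1-\gamma},\qquad
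\sigma\coloneqq t_r\wedge\inf\{j:|X_j-x|\geq s_r\},\qquad \xi\coloneqq X_\sigma-x\,.
\]
The path up to time $\sigma$ is an \defn{$r$-block}, and the block is \defn{cut} if $\sigma<t_r$. For a fresh walk, lattice symmetry gives $\E\xi=0$ and $\E\xi\xi^{\mathsf T}=D_rt_rI$ for some number $D_r=D_r(\beta)$. Consider the conditions
\begin{equation}\label{eq:regular}
|\E\xi|\leq r^{1-\kappa},\qquad
\bigl\|\E\xi\xi^{\mathsf T}-D_rt_rI\bigr\|\leq r^{2-\kappa},\qquad
\P\{\sigma<t_r\}\leq r^{-4}\,.
\end{equation}
A state is \defn{weakly regular} at scale $r$ if they hold with $\kappa=1/10$, and \defn{strongly regular} if they hold with $\kappa=1/2$. Both properties depend only on the edges within distance $s_r+1$ of $x$.

\begin{lemma}[One block]\label{lem:taylor}
Let $(E,x)$ be weakly regular at scale $r$, and let $D_r\leq2/d$. Suppose that $|\nabla^kf|\leq wr^{-k}$ on $B(x,s_r+1)$ for $k=1,2,3$. Then $\E|\xi|^2\leq Ct_r$ and
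\[
\bigl|\E f(x+\xi)-f(x)-\tfrac12D_rt_r\Delta f(x)\bigr|\leq Cwr^{-2-\gamma}t_r\,.
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:regular}. In the Taylor expansion of $f$, the errors in the terms of order one and two are at most $Cwr^{-1/10}\leq Cwr^{-2-\gamma}t_r$. The remainder is at most $Cwr^{-3}s_r\E|\xi|^2$.
\end{proof}

\subsection{Loads}

Let $\ell(r)$ be the largest scale not exceeding $r^{1-b}$. The \defn{load} of a cube $Q$ of side $r$ is
\[
\load_n(Q)\coloneqq\sum_{q}\min\bigl\{L_n(q),\ell(r)^{2+\eta}\bigr\}\,,
\]
where $q$ runs over the cubes of side $\ell(r)$ in $Q$. It is nondecreasing in $n$ and at most $L_n(Q)$. We say that $Q$ is \defn{within budget} at time $n$ if $\load_n(Q)\leq r^{2+\eta}$. We attach three bad events to $Q$.

\begin{itemize}
\item $\cA(Q)$ occurs at time $n$ if $\load_n(Q)\leq2r^{2+\eta}$ and at least one of the following holds: $L_n(Q^{(5)})>r^{C_0}$, or some cube in $Q^{(2)}$ with side in $[r^{1-2a},r^{1-a}]$ is not within budget.
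\item $\cW(Q)$ occurs at time $n$ if $Q$ is within budget, $X_n\in Q^{(1)}$, and $(E_n,X_n)$ is not weakly regular at scale $r$.
\item $\cS(Q)$ is defined like $\cW(Q)$, with strong regularity in place of weak regularity.
\end{itemize}

The last two events constrain only the load of $Q$, while they concern positions in the larger set $Q^{(1)}$. This will prevent an overloaded region from spreading unchecked.

\begin{lemma}[Descent]\label{lem:descent}
Let $\rho$ be a large scale and let $Q$ have side $r\geq\rho$. Suppose that $\load_n(Q)\leq2r^{2+\eta}$ and that $\cA(Q)$ has not occurred by time $n$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $y\in Q^{(2)}$, and suppose that $\cA(Q_u(y))$ has not occurred by time $n$ for any scale $u\in[\rho,r^{1-a}]$. Then each of these cubes is within budget at time $n$, and $L_n(Q_u(y))\leq u^{C_0}$.
\item If the hypothesis of \textup{(i)} holds for all $y\in Q^{(2)}$, then $L_n(q)\leq\rho^{2C_0}u^{2+\eta}$ for every cube $q\subset Q^{(2)}$ of side $u\in[\rho,r^{1-a}]$.
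\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use downward induction on $u$. If $u\geq r^{1-2a}$, then $Q_u(y)$ is within budget by the definition of $\cA(Q)$. Otherwise, the smallest scale $u_+\geq u^{1/(1-a)}$ satisfies $u_+^{1-2a}\leq u\leq u_+^{1-a}$ and $u_+\leq r^{1-a}$, and we use the definition of $\cA(Q_{u_+}(y))$. The bound on the local time then follows from the definition of $\cA(Q_u(y))$.

For $u\leq\rho^2$, part (ii) follows from (i). For larger $u$ we have $\ell(u)\geq\rho$. By upward induction, each subcube $q'$ of side $\ell(u)$ satisfies
\[
L_n(q')\leq\rho^{2C_0}\min\{L_n(q'),\ell(u)^{2+\eta}\}\,.
\]
Summing gives $L_n(q)\leq\rho^{2C_0}\load_n(q)$, and $q$ is within budget.
\end{proof}

\subsection{Explorations}

The definitions in this subsection are a variant of the demon of \citet{ElboimKozma2026}. An \defn{exploration} of a set $U$ is a nearest-neighbor path, adapted to some filtration and started anywhere, whose steps from sites of $U$ follow the once-reinforced rule determined by the edges it has crossed. Its steps from other sites are arbitrary. An exploration of $U$ is also an exploration of every subset of $U$, and the walk itself is an exploration of $\Z^d$.

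Let $U=Q^*$. The \defn{record} of $U$ consists of the starting point, if it lies in $U$, and the ordered list of steps so far with an endpoint in $U$. An event is \defn{local} to $U$ if it says that the record belongs at some time to a given collection of nonempty records. Its \defn{risk} is the supremum of its probability over all explorations of $U$. The events $\cA(Q)$, $\cW(Q)$ and $\cS(Q)$ are local to $Q^*$.

The \defn{value} $V_n$ of a local event is the supremum, over all rules for choosing future entrances to $U$, of its conditional probability given the record at time $n$. By the dynamic programming equation, $(V_n)$ is a supermartingale along every exploration. It changes only at steps with an endpoint in $U$, and it equals one once the event has occurred. At time zero, and at the first visit to $U$, it is at most the risk $p$. Hence
\begin{equation}\label{eq:doob}
\P\Bigl\{\sup_nV_n>\theta\Bigr\}\leq p/\theta\qquad\text{for every }\theta>0\,.
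\end{equation}

\begin{lemma}[Events in many cubes]\label{lem:product}
Consider a family of cubes $q$ of equal side, each with an event $\cB(q)$ that is local to $q^*$ and has risk at most $p$. Let $X$ be an exploration of the union of the sets $q^*$, and let $\zeta\leq\infty$ be a stopping time.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The probability that $\cB(q)$ occurs by time $\zeta$ is at most $p\,\P\{X\text{ visits }q^*\text{ by time }\zeta\}$.
\item Suppose that surely at most $N$ of the sets $q^*$ are visited by time $\zeta$. Then the number $Z$ of events that occur by time $\zeta$ satisfies $\P\{Z>C(pN+k)\}\leq Ce^{-k}$ for every $k\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by conditioning at the first visit to $q^*$. For (ii), split the family into $C$ classes such that no edge touches two sets $q^*$ of the same class. It suffices to treat one class. Let $V^q_n$ be the value of $\cB(q)$. Set $F^q_n\coloneqq1$ before the first visit to $q^*$, and $F^q_n\coloneqq(1+2V^q_n)/(1+2p)$ from then on. Each $F^q$ is a positive supermartingale and at most one of them changes at each step, so their product is a supermartingale. Therefore $\E3^Z\leq(1+2p)^N\leq e^{2pN}$, and Markov's inequality applies.
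\end{proof}

\subsection{The induction hypothesis}

Fix a scale $r_1$ such that simple random walk satisfies $\P\{\sigma<t_r\}\leq r^{-4}/2\leq1/20$ at every scale $r\geq r_1$. This is possible because $s_r^2/t_r\geq r^{2\gamma}$. Call a scale $r$ \defn{good} if $1/(2d)\leq D_r\leq2/d$ and $\cS(Q)$ has risk at most $r^{-2d}$ for cubes $Q$ of side $r$.

\begin{theorem}[All scales are good]\label{thm:induction}
There is $\beta_0>1$ such that, for $\beta\in[1,\beta_0]$, every scale $r\geq r_1$ is good. Moreover, $D_r$ converges as $r\to\infty$.
\end{theorem}

In Sections~\ref{sec:loads}--\ref{sec:coupling} we assume that $1\leq\beta\leq2$, that $r$ is a large scale, and that \emph{every scale in $[r_1,r)$ is good}. The conclusions of those sections then hold at all smaller large scales as well. Throughout, $Q$ is a cube of side $r$.

\section{Passing load bounds to smaller cubes}\label{sec:loads}

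\begin{proposition}[Loads]\label{prop:A}
The risk of $\cA(Q)$ is at most $\exp(-r^c)$.
\end{proposition}

Let $X$ be an exploration of $Q^*$. In this section, write
\[
\ell\coloneqq\ell(r),\qquad M\coloneqq r/\ell,\qquad m\coloneqq\ell^\eta,\qquad \lambda\coloneqq\ell^{-\eta/4}\,.
\]
Thus $r^b\leq M<2r^b$, the budget of a cube of side $\ell$ is $m\ell^2$, and $M^{d+2}=o(\ell^{\eta/8})$.

\begin{lemma}[A crude bound]\label{lem:crude}
With probability at least $1-e^{-r}$, we have $L_n(Q^{(5)})\leq r^{C_0}$ at every time $n$ with $\load_n(Q)\leq2r^{2+\eta}$.
\end{lemma}

\begin{proof}
Let $G$ be the Green function of $Q^*$ and fix $y\in Q$. For $z\in Q^{(5)}$, the strong Markov property gives $G(x,y)\geq G(x,z)G(z,y)/G(z,z)\geq cr^{2-d}G(x,z)$. So, for a suitable $C$, the function
\[
f\coloneqq Cr^{2d-2}G(\cdot,y)-\sum_{z\in Q^{(5)}}G(\cdot,z)
\]
is nonnegative. It vanishes off $Q^*$, satisfies $\max f\leq Cr^{2d-2}$, and has $\Delta_1f=2d\one_{Q^{(5)}}$ on $Q^*\setminus\{y\}$.

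As in \citet[Section~8]{BouRabeePeres2026}, multiply the increment $f(X_{j+1})-f(X_j)$ by $\beta$ whenever the step is a first crossing. When $X_j\in Q^*$, the modified increment has conditional mean $(\beta/\mu_j)\Delta_1f(X_j)$, where $\mu_j\leq2d\beta$ is the total weight at $X_j$. When $X_j\notin Q^*$, it is nonnegative. At most $Cr^d$ first crossings change $f$. Hence, after any stopping time, the conditional expected time spent in $Q^{(5)}$ before the next visit to $y$ is at most $Cr^{3d-2}$.

By Markov's inequality and iteration, the probability of spending time $r^{3d}$ in $Q^{(5)}$ before visiting $y$ is at most $2^{-cr^2}$. Take a union bound over $y\in Q$. Once every site of $Q$ has been visited, the load of $Q$ is $M^d\ell^{2+\eta}>2r^{2+\eta}$.
\end{proof}

\begin{lemma}[Weak Harnack inequality]\label{lem:harnack}
Let $u$ be nonnegative on $Q^{(4)}$ and its outer boundary, with $\Delta_1u\leq0$ on $Q^{(4)}$. Then, for every $S\subset Q^{(3)}$,
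\[
\sum_{y\in S}u(y)\leq C|S|^{2/d}r^{d-2}\min_Qu\,.
\]
\end{lemma}

\begin{proof}
Let $G$ be the Green function of $Q^{(4)}$, and let $U$ be the set of sites within sup-norm distance $7dr$ of $Q$. Set $\mu\coloneqq-(2d)^{-1}\one_U\Delta_1u\geq0$. Then $h\coloneqq u-G\mu$ is nonnegative, and it is harmonic in $U$. The Harnack inequality gives $h\leq C\min_Qu$ on $Q^{(3)}$, and the lower bound on $G$ gives $\mu(U)\leq Cr^{d-2}\min_Qu$. Now use $\sum_{y\in S}G(y,z)\leq C|S|^{2/d}$ and $|S|\leq C|S|^{2/d}r^{d-2}$.
\end{proof}

For $f\in C^3(\R^d)$, let
\[
\omega_f(x)\coloneqq\max_{1\leq k\leq3}\ \ell^k\sup_{B(x,3s_\ell)}|\nabla^kf|\,.
\]

\begin{lemma}[Test functions]\label{lem:test}
Suppose that $|f|\leq1$, $\omega_f\leq1$, and $\omega_f=0$ at all sites outside $Q^{(5)}$. With probability at least $1-2\exp(-c\ell^{\eta/2})$, the following holds for every $n$. If the state is strongly regular at scale $\ell$ at each time $j\leq n$ with $\omega_f(X_j)>0$, then
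\begin{equation}\label{eq:test}
\Bigl|\sum_{j\leq n}\Delta f(X_j)\Bigr|\leq C\lambda\Bigl(m+\ell^{-2}\sum_{j\leq n}\omega_f(X_j)\Bigr)\,.
\end{equation}
\end{lemma}

\begin{proof}
Divide the path into consecutive pieces. A piece is an $\ell$-block if it starts in $Q^{(5)}$ from a state that is strongly regular at scale $\ell$, and it is a single step otherwise.

Consider a block that starts at $x$ and has duration $\sigma$. Let $w$ be the maximum of $\ell^k|\nabla^kf|$ over $1\leq k\leq3$ and over $B(x,s_\ell+1)$. Then $w\leq\omega_f(X_j)$ throughout the block. With time counted from the start of the block, set
\[
Z\coloneqq f(X_\sigma)-f(x)-\tfrac12D_\ell\sum_{j<\sigma}\Delta f(X_j),\qquad \tau\coloneqq t_\ell/\ell^2\,.
\]
Condition on the past. Lemma~\ref{lem:taylor} and \eqref{eq:regular} give $|\E Z|\leq Cw\tau\ell^{-\gamma}$, $\E Z^2\leq Cw\tau$ and $\E\sigma\geq t_\ell/2$. Also $|Z|\leq C$. Since $\ell^{-\gamma}=o(\lambda)$, both bounded variables $\pm Z-\lambda w\sigma/\ell^2$ have mean at most $-\lambda w\tau/4$ and second moment at most $Cw\tau$. Therefore, for small $c$,
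\[
\E\exp\bigl(c\lambda(\pm Z-\lambda w\sigma/\ell^2)\bigr)\leq1\,.
\]
By the maximal inequality, outside an event of probability $2\exp(-c\lambda^2m)$, every partial sum over blocks satisfies
\[
\Bigl|\sum Z\Bigr|\leq\lambda m+\lambda\ell^{-2}\sum w\sigma\,.
\]

Under the hypothesis of the lemma, every single-step piece before time $n$ starts where $\omega_f=0$. It does not change $f$, and $\Delta f$ vanishes there. So the increments of $f$ over the completed blocks telescope to a number of size at most two. The last, incomplete piece contributes at most $C$ to the left side of \eqref{eq:test}. Since $\lambda m\geq1$ and $D_\ell\geq1/(2d)$, the bound follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:A}]
Call a cube $q\subset Q^{(4)}$ of side $\ell$ \defn{defective} if $\cS(q)$ ever occurs. By Lemma~\ref{lem:product}, there are at most $CM^\eta$ defective cubes, except with probability $C\exp(-M^\eta)$. The test functions used below all belong to a deterministic family of size at most $r^{CM^{2\eta}}$, and $M^{2\eta}\log r=o(\ell^{\eta/2})$. So, outside an event of probability $\exp(-r^c)$, this count holds together with the conclusions of Lemma~\ref{lem:crude} and of Lemma~\ref{lem:test} for the whole family.

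Work outside that event, and fix a time $n$ with $\load_n(Q)\leq2r^{2+\eta}$. We already know that $L_n(Q^{(5)})\leq r^{C_0}$. It remains to bound the loads of the smaller cubes.

\medskip
\noindent\emph{A superharmonic function.}
For $y\in\Z^d$ and a large integer $p=p(d)$, let
\[
\psi_y(x)\coloneqq\Bigl(2-\frac{|x-y|^2}{d\ell^2}\Bigr)_+,\qquad f_y\coloneqq\psi_y^p,\qquad v(y)\coloneqq\ell^{-2}\sum_{j\leq n}f_y(X_j)\,.
\]
If $q=Q_\ell(y)$, then $f_y\geq1$ on $q$, so $v(y)\geq L_n(q)/\ell^2$. Also $\omega_{f_y}$ vanishes at sites outside $q^{(1)}$, and $\omega_{f_y}\leq C(\psi_y+\ell^{-\gamma})^{p-3}$. Treating separately the cases $\psi_y\geq\ell^{-\eta/24}$ and $\psi_y<\ell^{-\eta/24}$, and taking $p$ large, we obtain
\[
\omega_{f_y}\leq C\ell^{\eta/8}f_y+r^{-C_0}\,.
\]

Suppose that $y\in Q^{(4)}$, that $v(y)\leq m$, and that $q$ is not defective. Then $q$ is within budget, so the state was strongly regular at scale $\ell$ at every visit to $q^{(1)}$ up to time $n$. Thus \eqref{eq:test} applies to $f_y/C$, and $\ell^{-2}\sum_{j\leq n}\omega_{f_y}(X_j)\leq C\ell^{\eta/8}m$. The lattice and continuum Laplacians of $f_y$ differ by at most $C\ell^{-3}\omega_{f_y}$. Hence
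\begin{equation}\label{eq:harmonic}
|\Delta_1v(y)|\leq C\ell^{-2-\eta/8}m\leq mr^{-2}M^{-d}\,.
\end{equation}

Let $H(y)$ be the probability that simple random walk from $y$ ever visits a defective cube, and let $u\coloneqq\min\{m,v+mH\}$. At a site of $Q^{(4)}$ where $u=m$, we have $\Delta_1u\leq0$. At any other site of $Q^{(4)}$, the function $H$ is harmonic and \eqref{eq:harmonic} applies. So $\Delta_1u\leq mr^{-2}M^{-d}$ on all of $Q^{(4)}$. Adding a concave quadratic with values in $[0,CmM^{-d}]$ makes $u$ superharmonic there.

Sum over the sites of the concentric box $Q^\circ$ of side $r/2$. The definition of the load and the hitting estimate for cubes give
\[
\sum_{Q^\circ}\min\{m,v\}\leq C\ell^{d-2}\load_n(Q),\qquad \sum_{Q^\circ}H\leq CM^\eta\ell^{d-2}r^2\,.
\]
Hence the superharmonic function has minimum at most $CmM^{2-d+\eta}$ on $Q$. Lemma~\ref{lem:harnack} yields
\begin{equation}\label{eq:weak}
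\sum_{y\in S}u(y)\leq C|S|^{2/d}\ell^{d-2}mM^\eta\qquad\text{for every }S\subset Q^{(3)}\,.
\end{equation}

\medskip
\noindent\emph{Few cubes are bad.}
Call a cube $q\subset Q^{(3)}$ of side $\ell$ \defn{bad} if it is defective or $L_n(q)>m\ell^2$, and let $k$ be the number of bad cubes. On bad cubes $u=m$, and on each other cube $q$ we have $u\geq L_n(q)/\ell^2$. Apply \eqref{eq:weak} to the union of the bad cubes, and then to $Q^{(3)}$. This gives
\begin{equation}\label{eq:few}
k\leq CM^{\eta d/(d-2)}\leq CM^{2\eta},\qquad \sum_{q\subset Q^{(3)}\text{ not bad}}L_n(q)\leq Cr^{2+\eta}\,.
\end{equation}
In particular, $k^{d+1}\leq CM^{1/40}$.

\medskip
\noindent\emph{Cubes of intermediate size.}
Let $Q'\subset Q^{(2)}$ have center $x'$ and side $r'\in[r^{1-2a},r^{1-a}]$. Then $r/r'\leq M^{1/d}$, so $r'\geq M^{3/4}\ell$. Fix a smooth radial function $0\leq\phi\leq1$ that equals one on $B(0,\sqrt d)$ and vanishes off $B(0,d)$. Let $f$ be the solution, vanishing at infinity, of
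\[
\Delta f(x)=\phi\Bigl(\frac{x-x'}{r'}\Bigr)-\Bigl(\frac{r'}r\Bigr)^d\phi\Bigl(\frac{x-x'}r\Bigr)\,.
\]
The right side is radial about $x'$ and has integral zero, so $f$ vanishes off $B(x',dr)$. Moreover, $|\nabla^jf|\leq C(r')^{2-j}$ for $0\leq j\leq3$.

We flatten $f$ near the bad cubes. Put a ball of radius $C\ell$ around each of them. As long as two balls intersect, replace them by one ball containing both. This produces disjoint balls $B_i=B(c_i,R_i)$, with integer centers and radii and $\sum_iR_i\leq Ck\ell$, such that the $\ell$-neighborhood of each bad cube lies in some $B(c_i,R_i-\ell)$. Let $\chi_i$ be a standard radial cutoff that equals one on $B(c_i,R_i-\ell)$, vanishes off $B_i$, and has $|\nabla^j\chi_i|\leq C\ell^{-j}$. Set
\[
g\coloneqq f+\sum_i\chi_i\,\bigl(f(c_i)-f\bigr)\,.
\]
There are at most $r^{CM^{2\eta}}$ possibilities for $g$. On the balls, $\ell^j|\nabla^jg|\leq Ckr'\ell$ for $j=1,2,3$. The function $\omega_g$ vanishes on the bad cubes and at all sites outside $Q^{(3)}$. The remaining cubes are within budget and not defective, so \eqref{eq:test} applies to $g/(Cr^2)$. With \eqref{eq:few}, it gives
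\[
\Bigl|\sum_{j\leq n}\Delta g(X_j)\Bigr|\leq Cr^2\lambda mM^{2+\eta}\leq m\ell^2\,.
\]

Off the balls, $\Delta g\geq\one_{Q'}-(r'/r)^d$. The balls meet at most $Ck^d$ cubes of side $\ell$. On the balls, $|\Delta g|\leq Ckr'/\ell$, and $\Delta g$ is nonzero only in cubes with local time at most $m\ell^2$. Using \eqref{eq:few} again,
\begin{equation}\label{eq:outside}
L_n\Bigl(Q'\setminus\bigcup_iB_i\Bigr)\leq m\ell^2+C(r'/r)^dr^{2+\eta}+Ck^{d+1}m\ell r'\,.
\end{equation}
Each cube of side $\ell$ contains at most $CM$ cubes of side $\ell(r')$, and each of these contributes at most $m\ell^2$ to the load of $Q'$. So $\load_n(Q')$ exceeds the right side of \eqref{eq:outside} by at most $Ck^dMm\ell^2$. All four terms are $o((r')^{2+\eta})$, because $r'\geq M^{3/4}\ell$, $r'/r\leq r^{-a}$ and $d>2+\eta$. Hence $Q'$ is within budget.
\end{proof}

\section{Weak regularity}\label{sec:weak}

\begin{proposition}[Weak regularity]\label{prop:W}
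The risk of $\cW(Q)$ is at most $\exp(-r^c)$. Moreover, $|D_r-D_\ell|\leq r^{-1/10}$ for every scale $\ell\in[r^{4/5}/4,r^{4/5}]$.
\end{proposition}

\begin{proof}
Fix such an $\ell$. Let $K\coloneqq\lceil r^{1/1000}\rceil$, and let $\rho$ be the largest scale with $\rho^{2C_0}\leq K$. Let $\cB$ be the union of the following events:
\begin{itemize}
\item $\cA(q)$, for $q=Q$ or for some cube $q\subset Q^{(2)}$ with side in $[\rho,r^{1-a}]$;
\item $\cS(q)$ occurs for more than $K$ cubes $q\subset Q^{(2)}$ of side $\ell$.
\end{itemize}
By Proposition~\ref{prop:A} and Lemma~\ref{lem:product}, the risk of $\cB$ is at most $\exp(-2r^c)$. By \eqref{eq:doob}, its value stays below $\exp(-r^c)$ except with probability $\exp(-r^c)$. It therefore suffices to prove weak regularity at a time $n$ when the value is this small, $Q$ is within budget, and $X_n\in Q^{(1)}$.

Condition on such a record and continue by the once-reinforced rule. Let $\sigma$ and $\xi$ be the duration and displacement of the next $r$-block. This block stays well inside $Q^{(2)}$ and keeps the load of $Q$ below $2r^{2+\eta}$. Off $\cB$, Lemma~\ref{lem:descent} shows that up to time $n+\sigma$ every cube of side $\ell$ in $Q^{(2)}$ is within budget and has local time at most $K\ell^{2+\eta}$. So the state is strongly regular at scale $\ell$, except possibly in a collection of at most $K$ such cubes.

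Divide the path after time $n$ into pieces. A piece is an $\ell$-block if its initial state is strongly regular at scale $\ell$, and a single step otherwise. Let $N$ be the number of $\ell$-blocks that start before time $n+\sigma$, and let $\xi_1,\xi_2,\ldots$ be their displacements. Put $N_0\coloneqq\lfloor t_r/t_\ell\rfloor$, which has order $(r/\ell)^{2-4\gamma}$, and
\[
Z\coloneqq\sum_{i\leq N\wedge2N_0}\bigl(\xi_i-\E[\xi_i\mid\text{the past at the start of block }i]\bigr)\,.
\]
Azuma's inequality gives $\P\{|Z|>s_r/2\}\leq C\exp(-c(r/\ell)^{2\gamma})$. The probability that more than $K$ of the first $2N_0$ blocks are cut is at most $(2N_0\ell^{-4})^K$. Exclude these two events and $\cB$, which together have probability at most $\exp(-r^c)$. Then $N\leq N_0+K+1<2N_0$.

The single steps take total time at most $K^2\ell^{2+\eta}$. They form runs, and each run has displacement at most $CK\ell$ because it stays in the exceptional cubes until its last step. Every run except the first follows a block that ends in an exceptional cube. At most $K$ of these blocks are cut. Each of the others spends time $t_\ell$ in the $3^d$ cubes around an exceptional cube. Thus there are at most $CK^2\ell^{\eta+4\gamma}$ runs.

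The conditional means of the $\xi_i$ add up to at most $2N_0\ell^{1/2}$, and the overshoot of the last block is at most $Cs_\ell$. Therefore
\[
|\xi-Z|\leq CK^3\ell^{1+\eta+4\gamma}+2N_0\ell^{1/2}+Cs_\ell\leq r^{0.85}\,.
\]
In particular $|\xi|<s_r$, so $\sigma=t_r$. Counting steps now gives
\[
|Nt_\ell-t_r|\leq(K+1)t_\ell+K^2\ell^{2+\eta}\leq r^{1.7}\,.
\]

On the excluded events, $\xi$, $Z$ and $N$ are bounded by powers of $r$, so these events are negligible in expectations. We conclude that $\P\{\sigma<t_r\}\leq r^{-4}$ and $|\E\xi|\leq2r^{0.85}$. By orthogonality of martingale increments and \eqref{eq:regular},
\[
\E\xi\xi^{\mathsf T}=\E ZZ^{\mathsf T}+O(r^{1.85})
=D_\ell t_\ell\,\E[N\wedge2N_0]\,I+O(N_0\ell^{3/2}+r^{1.85})
=D_\ell t_rI+O(r^{1.85})\,.
\]
This applies in particular to a fresh walk started in $Q$, at time $n=0$. Hence $|D_r-D_\ell|\leq Cr^{1.85}/t_r\leq Cr^{-0.11}$. Substituting back proves \eqref{eq:regular} with $\kappa=1/10$.
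\end{proof}

Call a cube $q$ \defn{faulty} once $\cA(q)$ or $\cW(q)$ has occurred. By Propositions~\ref{prop:A} and~\ref{prop:W}, there is $\alpha=\alpha(d)\in(0,1)$ such that, for every large scale $u\leq r$,
\begin{equation}\label{eq:faulty}
\text{the risk that a cube of side $u$ becomes faulty is at most }\exp(-u^\alpha)\,.
\end{equation}

\section{Hitting estimates}\label{sec:hitting}

The estimates of this section use $d\geq4$ in an essential way.

\begin{lemma}[Two supermartingales]\label{lem:hitting}
Let $X$ be the walk from any state, let $y\in\Z^d$, and let $\rho$ be a large scale. Let $\zeta$ be a bounded stopping time such that $|X_j-y|\leq r^{1-a}/2$ for $j\leq\zeta$. Suppose that, whenever $j<\zeta$ and $|X_j-y|\geq\rho$, the state is weakly regular at the smallest scale that is at least $|X_j-y|$. Then
\begin{gather}
\P\{|X_j-y|\leq\rho\text{ for some }j\leq\zeta\}\leq C\rho^2(1+|X_0-y|)^{-2}\,,\label{eq:hit}\\
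\E\exp\Bigl(c\sum_{j<\zeta}|X_j-y|^{-2}\one_{\{|X_j-y|\geq\rho\}}\Bigr)\leq r\,.\label{eq:expmoment}
\end{gather}
\end{lemma}

\begin{proof}
Write $u=|x-y|$, and let $\hat u$ be the smallest scale that is at least $u$. Divide the path into pieces. A piece that starts at distance $u\geq\rho$ is a $\hat u$-block, and any other piece is a single step. Stop at the first end of a piece at or after $\zeta$. A block moves the walk by at most $u/4$.

Recall that $\Delta u^{-p}=p(p+2-d)u^{-p-2}$. For $d\geq4$ and large $u$, it follows that
\[
\Delta\bigl(u^{-2}-u^{-2-\gamma/2}\bigr)\leq-cu^{-4-\gamma/2},\qquad \Delta u^{-1}\leq-u^{-3}\,.
\]
The errors in Lemma~\ref{lem:taylor} for these two functions are at most $Cu^{-4-\gamma}t_{\hat u}$ and $Cu^{-3-\gamma}t_{\hat u}$, respectively. They are smaller than the main terms.

So $u^{-2}-u^{-2-\gamma/2}$ is a nonnegative supermartingale at the ends of pieces, until a piece ends at distance less than $2\rho$. We may assume that $|X_0-y|\geq2\rho$. If the walk comes within distance $\rho$ of $y$ by time $\zeta$, then such a piece exists, and the first one ends at distance in $[\rho,2\rho)$. Optional stopping gives \eqref{eq:hit}.

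Now let $F\coloneqq\min\{u^{-1},\rho^{-1}\}$. A block multiplies the expectation of $F$ by at most $1-ct_{\hat u}/u^2$, and it adds at most $2t_{\hat u}/u^2$ to the sum in \eqref{eq:expmoment}. A single step starts where $F$ is maximal and adds nothing to the sum. Thus, for small $c$, the product of $F$ and the exponential of $c$ times the sum is a supermartingale. It starts below one, and $F\geq1/r$ at the end.
\end{proof}

Here is how we verify the hypothesis. If $Q_{\hat u}(y)$ is within budget and not faulty, then the state is weakly regular at scale $\hat u$ whenever the walk is at distance $u$ from $y$. The budgets are supplied by Lemma~\ref{lem:descent}.

\begin{lemma}[Green function of a fresh walk]\label{lem:green}
Let $Y$ be a fresh walk from the origin, and let $\tau\coloneqq t_r\wedge\inf\{k:|Y_k|\geq2s_r+2\}$. Then, for every $y\in\Z^d$,
\[
\E\,\#\{k\leq\tau:Y_k=y\}\leq C(1+|y|)^{-2}\,.
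\]
\end{lemma}

\begin{proof}
We may assume that $|y|\leq2s_r+3$. The cube $Q_r(y)$ is within budget up to time $\tau$, since $\tau\leq t_r$. Let $h(\rho)$ be the probability that $Y$ comes within distance $\rho$ of $y$ by time $\tau$. Choose a constant scale $A$ such that $Q_u(y)^*\subset B(y,Au)$ for all $u$. By \eqref{eq:faulty} and Lemma~\ref{lem:product}(i), the cube $Q_u(y)$ is faulty by time $\tau$ with probability at most $e^{-u^\alpha}h(Au)$.

Let $\rho\leq r$ be a large scale. Stop the walk at $\tau$, or earlier if some $Q_u(y)$ with $\rho\leq u\leq r$ becomes faulty. Lemma~\ref{lem:descent} and \eqref{eq:hit} give
\[
h(\rho)\leq C\rho^2(1+|y|)^{-2}+\sum_{\rho\leq u\leq r}e^{-u^\alpha}h(Au)\,,
\]
where the sum runs over scales. Fix a large constant scale $\rho_1$ with $\sum_{u\geq\rho_1}A^2u^2e^{-u^\alpha}\leq1/2$. Let $H$ be the supremum of $h(\rho)(1+|y|)^2/\rho^2$ over scales $\rho\geq\rho_1$. It is finite, and scales $\rho>r$ contribute at most one. The display gives $H\leq C+H/2$, so $H\leq C$.

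Suppose that $u$ is the largest scale in $[\rho_1,r]$ for which $Q_u(y)$ is faulty by time $\tau$. Then $Y$ visits $y$ at most $(2u)^{C_0}$ times. This follows from Lemma~\ref{lem:descent}(i) if $2u\leq r^{1-a}$, and from $\tau\leq t_r$ otherwise. If there is no such scale, there are at most $\rho_1^{C_0}$ visits. So the expected number of visits is at most
\[
\rho_1^{C_0}h(\rho_1)+\sum_{u\geq\rho_1}(2u)^{C_0}e^{-u^\alpha}h(Au)\leq C(1+|y|)^{-2}\,.\qedhere
\]
\end{proof}

\section{Coupling with a fresh walk}\label{sec:coupling}

For an $r$-block started from $(E,x)$, let $\nu$ be the number of times $1\leq j\leq\sigma$ at which $X_j$ is neither an earlier site of the block nor an endpoint of an edge in $E$. Let $\varrho_rt_r$ be the mean of $\nu$ for a fresh walk.

\begin{proposition}[Strong regularity]\label{prop:S}
There is $\varepsilon_1=\varepsilon_1(d)>0$ such that, if $\beta\leq1+\varepsilon_1$, then the risk of $\cS(Q)$ is at most $r^{-2d}$. This remains true if, in the definition of $\cS(Q)$, we add to strong regularity the condition
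\begin{equation}\label{eq:new-sites}
|\E\nu-\varrho_rt_r|\leq r^{1/2}\,.
\end{equation}
\end{proposition}

Let $\rho_*$ be the smallest scale that is at least $(\log r)^{1/d}$, and let $\rho_0$ be the smallest scale that is at least $(\log r)^{2/\alpha}$. Put $K\coloneqq\lceil(\log r)^2\rceil$ and $R\coloneqq\rho_0(\log r)^4$. Let $\cB$ be the union of the following events:
\begin{itemize}
\item $Q$, or some cube in $Q^{(2)}$ with side in $[\rho_0,r^{1-a}]$, becomes faulty;
\item for some scale $u\in[\rho_*,\rho_0]$, a ball of radius $R$ centered at a site meets more than $K$ faulty cubes of side $u$ in $Q^{(2)}$.
\end{itemize}
Since $R^d\exp(-\rho_*^\alpha)\to0$, equation~\eqref{eq:faulty} and Lemma~\ref{lem:product} bound the risk of $\cB$ by $r^C\exp(-c(\log r)^2)$. By \eqref{eq:doob}, its value stays below $r^{-4}$ except with probability $r^{-2d}$.

Fix a record for which this value is at most $r^{-4}$, the cube $Q$ is within budget, and the current site $x_0$ lies in $Q^{(1)}$. It suffices to prove that the current state is strongly regular and satisfies \eqref{eq:new-sites}. Continue by the once-reinforced rule and reset the clock, so that $X_0=x_0$. Local times, loads and faults still include the earlier history. Let $\sigma$ be the duration of the next $r$-block. Let $O$ be the set of sites in $B(x_0,s_r+1)$ that are endpoints of edges crossed before time zero.

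Call a time $j\geq0$ \defn{clear} if
\begin{equation}\label{eq:clear}
\sum_{x\in\{X_0,\ldots,X_j\}}(1+|x-X_j|)^{-2}\leq C_1\log r\,,
\end{equation}
where $C_1=C_1(d)$ is chosen in the next proof. The sum does not involve the history before time zero.

\begin{lemma}[Clear times and old sites]\label{lem:clear}
We have $\P\{\sigma<t_r\}\leq r^{-4}$ and
\begin{equation}\label{eq:old}
\E\,\#\{0\leq j\leq\sigma:X_j\in O\}\leq(\log r)^Cr^\eta\,.
\end{equation}
Moreover, there is an integer $w\leq(\log r)^C$ such that, with probability at least $1-Cr^{-4}$, the block is not cut and every interval $[j,j+w]\subset[0,t_r]$ contains a clear time.
\end{lemma}

\begin{proof}
The value of $\cB$ is less than one, so $\cW(Q)$ has not occurred. Hence the current state is weakly regular at scale $r$, which gives the first claim. Up to time $\sigma$, the load of $Q$ is at most $2r^{2+\eta}$. So, until $\cB$ occurs, Lemma~\ref{lem:descent} applies with $\rho=\rho_0$.

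Part (ii) of that lemma gives $|O\cap B(x_0,u)|\leq(\log r)^Cu^{2+\eta}$ for all $u\geq1$. Off $\cB$, each site is visited at most $\rho_0^{C_0}$ times by time $\sigma$. Apply \eqref{eq:hit} to each $y\in O$, with $\rho=\rho_0$, stopping at $\sigma$ or when $\cB$ occurs. The left side of \eqref{eq:old} is then at most
\[
C\rho_0^{C_0+2}\sum_{y\in O}(1+|y-x_0|)^{-2}+(t_r+1)r^{-4}\leq(\log r)^Cr^\eta\,.
\]

For a site $y\in B(x_0,s_r+1)$, let $\zeta_y$ be the minimum of $\sigma$ and the first time at which $Q$, or some $Q_u(y)$ with $\rho_*\leq u\leq r^{1-a}$, is faulty. By Lemma~\ref{lem:descent}(i), we may apply \eqref{eq:expmoment} with $\rho=\rho_*$ and $\zeta=\zeta_y$. Markov's inequality and a union bound show that, with probability at least $1-r^{-4}$,
\begin{equation}\label{eq:potential}
\sum_{j<\zeta_y}|X_j-y|^{-2}\one_{\{|X_j-y|\geq\rho_*\}}\leq C\log r\qquad\text{for all these }y\,.
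\end{equation}

Suppose that \eqref{eq:potential} holds, that $\sigma=t_r$, and that $\cB$ does not occur. By Lemma~\ref{lem:descent}(ii), there is $w\leq(\log r)^C$ such that the walk leaves $B(X_j,R)$ during every interval $[j,j+w]\subset[0,t_r]$. The faulty cubes with side in $[\rho_*,\rho_0]$ that meet this ball have diameters adding up to at most $CK\rho_0=o(R)$. So, before leaving the ball, the walk visits a site $y$ that lies in none of them. For this site $\zeta_y=\sigma$. At the time of that visit, sites within distance $\rho_*$ of $y$ contribute at most $C\rho_*^d\leq C\log r$ to the sum in \eqref{eq:clear}. The other sites are covered by \eqref{eq:potential}. So that time is clear for a suitable $C_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:S}]
Write $\varepsilon\coloneqq\beta-1$. Let $X'$ be a fresh walk from $x_0$. It is an exploration of $Q^*$ for which the value of $\cB$ at time zero is at most $r^{-4}$, so Lemma~\ref{lem:clear} also applies to $X'$. We use primes for quantities that refer to $X'$.

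\medskip
\noindent\emph{The coupling.}
We build $X$ and $X'$ together, each with its own clock, by alternating pauses and rounds. The construction stops as soon as one of the walks completes its $r$-block. The other then finishes its block independently.

In a \defn{pause}, $X$ takes at least one step on its own and continues until its next clear time. Then $X'$ does the same.

In a \defn{round}, both walks try to copy the increments of a new independent fresh walk $Y$, revealed one step at a time. Say that one of the two walks \defn{touches} if its current site was visited by it between its time zero and the start of the round, inclusive. Before each step we apply the first of these rules that is relevant.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $X$ is in $O$, the round ends.
\item If neither walk touches, both take the next step of $Y$.
\item Otherwise, toss an independent coin. With probability $1-2\varepsilon$, both take the next step of $Y$. With probability $2\varepsilon$ the coin \defn{fails}: each walk takes a step from a residual law, and the round ends.
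\end{enumerate}
In case (b), the crossed edges at the current site are the same for all three walks, up to translation, so their step laws agree. In case (c), let $p$ be the step law of either walk and let $p_Y$ be that of $Y$. Every step probability lies between $1/(2d\beta)$ and $\beta/(2d)$, so $p\geq\beta^{-2}p_Y\geq(1-2\varepsilon)p_Y$. We take $(p-(1-2\varepsilon)p_Y)/(2\varepsilon)$ as the residual law. Thus every step of $X$ and $X'$ has the correct conditional law given all that has been revealed, and both walks have the correct marginal laws.

\medskip
\noindent\emph{The number of rounds.}
At the start of a round, imagine $Y$ and the coins continued up to the time $\tau$ of Lemma~\ref{lem:green}. The round cannot last longer, because by then $X$ would have completed its block. Let $J$ be the number of times $k\leq\tau$ at which at least one walk would touch if both copied $Y$ throughout. Both walks start the round at clear times. Conditionally on the past, Lemma~\ref{lem:green} and \eqref{eq:clear} therefore give
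\begin{equation}\label{eq:contacts}
\E J\leq C\log r\,.
\end{equation}
By Jensen's inequality, the conditional probability that none of these $J$ coins fails is
\[
\E(1-2\varepsilon)^J\geq(1-2\varepsilon)^{C\log r}\geq r^{-1/100}\,,
\]
provided that $\varepsilon\leq\varepsilon_1(d)$. Here it matters that $C$ does not depend on $\beta$.

A round in which no coin fails either ends the construction or ends by rule (a). Different rounds end at different times of $X$, since each pause contains a step. If $N$ is the number of rounds, then \eqref{eq:old} gives
\[
\E N\leq r^{1/100}\bigl(1+(\log r)^Cr^\eta\bigr)\leq r^{1/50}\,.
\]

\medskip
\noindent\emph{The distance between the walks.}
With probability at least $1-Cr^{-4}$, the last conclusion of Lemma~\ref{lem:clear} holds for both walks. On that event, each walk takes at most $w+1$ steps in each pause. When the construction stops, each has therefore taken at most $P\coloneqq(N+1)(w+2)$ steps that were not copied from some $Y$. One of the walks has taken $t_r$ steps, so the other has at most $P$ steps left. The copied increments are identical, whether or not their round ended in failure. Hence $|\xi-\xi'|\leq3P$.

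A copied step reaches a new site for both walks or for neither, unless it makes one of them touch or takes $X$ to $O$. So, on the same event,
\[
|\nu-\nu'|\leq3P+\sum_{\text{rounds}}(J+1)\,.
\]
Off that event both differences are at most $2r^2$. Using \eqref{eq:contacts} and the bound on $\E N$, we obtain
\[
\E|\xi-\xi'|\leq r^{1/10},\qquad \E|\nu-\nu'|\leq r^{1/10}\,.
\]
Now $\E\xi'=0$, $\E\xi'\xi'^{\mathsf T}=D_rt_rI$ and $\E\nu'=\varrho_rt_r$, while $|\xi|,|\xi'|\leq s_r+1$. This proves the first two conditions of \eqref{eq:regular} with $\kappa=1/2$, as well as \eqref{eq:new-sites}. The third condition is in Lemma~\ref{lem:clear}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:induction}]
Choose a scale $r_2\geq r_1$ that is large enough for Propositions~\ref{prop:W} and~\ref{prop:S} and satisfies $\sum_{u\geq r_2}2u^{-1/10}\leq1/(10d)$, the sum running over scales. This choice does not depend on $\beta$.

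When $\beta=1$, every state has $\E\xi=0$ and $\E\xi\xi^{\mathsf T}=D_rt_rI$. Also $dD_r=\E\sigma/t_r\in[0.95,1]$ for $r\geq r_1$. For general $\beta$, the law of an $r$-block is within total variation distance $2(\beta-1)t_r$ of its law for simple random walk, uniformly in the state. So we can choose $\beta_0\in(1,1+\varepsilon_1]$ such that, for $\beta\in[1,\beta_0]$ and every scale $r\in[r_1,r_2]$, all states are strongly regular and $|dD_r-1|\leq1/10$. These scales are good.

Let $r>r_2$, and suppose that all scales in $[r_1,r)$ are good. For a scale $u\in[r_2,r)$, the interval $[(2u)^{4/5}/4,u^{4/5}]$ contains a scale $\ell$. Applying Proposition~\ref{prop:W} at $u$ and at $2u$ with this $\ell$ gives $|D_{2u}-D_u|\leq2u^{-1/10}$. Hence $|dD_r-1|\leq1/5$. Proposition~\ref{prop:S} bounds the risk of $\cS(Q)$, so $r$ is good. The bounds on $|D_{2u}-D_u|$ are summable, so $D_r$ converges.
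\end{proof}

\section{Local times, range and scaling limit}\label{sec:range}

Fix $\beta\in[1,\beta_0]$, and let $X$ be the walk on $\Z^d$ started at the origin. By Theorem~\ref{thm:induction}, equation~\eqref{eq:faulty} and Proposition~\ref{prop:S} hold at all large scales. At any fixed time, all sufficiently big cubes are within budget. So Lemma~\ref{lem:descent}(i) gives the following for every site $y$, time $n$ and large scale $\rho$:
\begin{equation}\label{eq:level}
\begin{gathered}
\text{if no cube $Q_u(y)$ with $u\geq\rho$ is faulty by time $n$,}\\
\text{then $Q_\rho(y)$ is within budget at time $n$ and $L_n(y)\leq\rho^{C_0}$.}
\end{gathered}
\end{equation}
For each scale, at most $C(n+1)$ of the sets $q^*$ are visited by time $n$.

\begin{proof}[Proof of Theorem~\ref{thm:transience}]
By \eqref{eq:level} and \eqref{eq:faulty}, for every large scale $\rho$,
\[
\P_\beta\{L_\infty(z)>\rho^{C_0}\}\leq\sum_{u\geq\rho}e^{-u^\alpha}\leq Ce^{-\rho^\alpha}\,.\qedhere
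\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Let $\delta\coloneqq1/(4(d+C_0))$, let $\rho$ be a large constant scale, and let $n$ be large. By Lemma~\ref{lem:product}, the following two statements hold with probability at least $1-\exp(-n^c)$. No cube of side greater than $n^\delta$ is faulty by time $n$. For each scale $u\in[\rho,n^\delta]$, at most $C(ne^{-u^\alpha}+\sqrt n)$ cubes of side $u$ are faulty by time $n$.

Consider the sites that lie in a faulty cube of side at least $\rho$, and group them by the largest such side $u$. By \eqref{eq:level}, their total local time is at most
\[
\sum_{\rho\leq u\leq n^\delta}C\bigl(ne^{-u^\alpha}+\sqrt n\bigr)u^d(2u)^{C_0}\leq n/2\,,
\]
if $\rho$ is large enough. Every other site has local time at most $\rho^{C_0}$. Hence $|R_n|\geq n/(2\rho^{C_0})$. Bounded values of $n$ are covered by decreasing $c$, since $|R_n|\geq1$.
\end{proof}

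\begin{proof}[Proofs of Theorems~\ref{thm:main} and~\ref{thm:clt}]
The bound on $\E_\beta|R_n|$ follows from Theorem~\ref{thm:tail}. For the limit theorems, let $n$ be large and let $r$ be any scale in $[n^{0.45},4n^{0.45}]$. Divide the path into consecutive $r$-blocks, and consider the first $N\coloneqq\lfloor n/t_r\rfloor$ of them.

By \eqref{eq:level}, Proposition~\ref{prop:S} and Lemma~\ref{lem:product}(i), all states up to time $n$ are strongly regular at scale $r$ and satisfy \eqref{eq:new-sites}, except with probability
\[
Cn\sum_{u\geq r}e^{-u^\alpha}+Cnr^{-2d}\leq Cn^{-2}\,.
\]
If some block starts from a state without these properties, replace it and all later blocks by independent fresh blocks. Every block then satisfies \eqref{eq:regular} with $\kappa=1/2$ and \eqref{eq:new-sites}, conditionally on the earlier ones. With probability at least $1-Cn^{-3/2}$, no block is replaced or cut.

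On that event, $|R_n|=\sum_{i\leq N}\nu_i+O(t_r)$, where $\nu_i\leq t_r$ counts the new sites in block $i$. Since $t_r\leq Cn^{0.89}$, Azuma's inequality and \eqref{eq:new-sites} give
\[
\P_\beta\bigl\{\bigl||R_n|/n-\varrho_r\bigr|>Cn^{-0.04}\bigr\}\leq Cn^{-3/2}\,.
\]
For every large scale $r$, there is an $n$ for which this applies to both $r$ and $2r$. Hence $|\varrho_{2r}-\varrho_r|\leq Cr^{-0.08}$, and $\varrho_r$ converges to some $\varrho$. The Borel--Cantelli lemma gives $|R_n|/n\to\varrho$ almost surely, and $\varrho\geq c$ by Theorem~\ref{thm:tail}.

Finally, let $D\coloneqq\lim_rD_r$. Each block has diameter at most $Cs_r=o(\sqrt n)$. The conditional means of the displacements have total size at most $Nr^{1/2}=o(\sqrt n)$. Each conditional covariance equals $t_r(DI+o(1))$, uniformly over the blocks. The martingale functional central limit theorem \citep[Theorem~7.1.4]{EthierKurtz1986} gives Theorem~\ref{thm:clt} on the time interval $[0,1]$. Rescaling $n$ gives it on every compact interval.
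\end{proof}

\section{Open questions}\label{sec:questions}

\begin{problem}[Dimension three]\label{prob:three}
Is the walk on $\Z^3$ transient, with linear range, for all $\beta$ sufficiently close to one?
\end{problem}

We have not been able to settle this. The arguments of Sections~\ref{sec:loads} and~\ref{sec:weak} rest on potential theory that is also available in dimension three, but the coupling of Section~\ref{sec:coupling} breaks down. Two random walk paths of diameter $r$ in $\Z^3$ have of order $r$ common sites. Counting contacts therefore allows an error as large as the displacement itself. A proof along these lines would have to find cancellation among the effects of different contacts.

\begin{problem}[High dimensions]\label{prob:high}
Fix any $\beta>1$. Is the range linear in all sufficiently high dimensions?
\end{problem}

\begin{problem}[Strong reinforcement]\label{prob:strong}
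Fix $d\geq4$. Is there a finite $\beta$ for which $\E_\beta|R_n|=o(n)$?
\end{problem}

Problem~\ref{prob:strong} is a weak form of the upper bound asked for by \citet[Problem~1]{BouRabeePeres2026}. Together with Theorem~\ref{thm:main}, a positive answer would establish a phase transition for the range.

\end{document}
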